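\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator*{\av}{av}

\title[Removable sets for Zygmund spaces]{Removable sets, dyadic capacities and smooth measures for Zygmund spaces}
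\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the compact plane sets that are removable for analytic functions in the Zygmund class. The criterion comes from two equivalent dyadic capacities. The first is a maximum over nonnegative step functions, and the second is the least cost of a finite tree that avoids the set. We show that Zygmund analytic capacity is comparable to this least cost, and that every nonremovable set carries a positive Zygmund measure. The method also covers weighted and little Zygmund classes, and it describes the compact subsets of $\R^n$ that carry Zygmund measures. Finally, we prove that removability is not preserved by bi-Lipschitz maps, even when their constant is arbitrarily close to one.
\end{abstract}

\maketitle

\section{Introduction}

The Zygmund class $\Lambda_*$, introduced in \cite{Z}, consists of the continuous functions with
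\[
|f(z+h)+f(z-h)-2f(z)|\le C|h|.
\]
It contains the Lipschitz functions, and it is locally contained in every H\"older class of order less than one. A compact set $E\subset\C$ is \emph{removable} for a class if every function of that class which is analytic near $E$, except possibly on $E$, is analytic on $E$ too. Precise definitions are in Section~\ref{sec:prelim}.

Three questions guide this paper. Which compact sets are removable for $\Lambda_*$? Which compact sets carry a nonzero positive Zygmund measure? Is removability a metric property, that is, one preserved by bi-Lipschitz maps?

For the neighbouring classes, removability is well understood. Dolzhenko \cite{Dol} proved that $E$ is removable for the H\"older class of order $s\in(0,1)$ exactly when $\mathcal H^{1+s}(E)=0$. The condition is $\mathcal H^1(E)=0$ for BMO (Kaufman \cite{K1}), and zero area for the Lipschitz class (Uy \cite{U1}). For bounded functions, Tolsa \cite{T1,T2} showed that analytic capacity is determined by positive measures, is semiadditive, and changes by a bounded factor under bi-Lipschitz maps.

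The Zygmund class does not follow this pattern. A \emph{Zygmund measure}, also called a smooth measure, satisfies
\begin{equation}\label{eq:zm}
|\mu(Q)-\mu(\widetilde Q)|\le C|Q|
\end{equation}
for all adjacent cubes $Q,\widetilde Q$ of equal size. Kahane \cite{Kah} found a positive Zygmund measure on a compact null set of the line, and Uy \cite{U2} found a nonremovable set of zero area. Makarov \cite{M} obtained the sharp Hausdorff measure estimate for Zygmund measures by martingale methods. Carmona and Donaire \cite{CD} proved the corresponding sufficient condition for removability, with the gauge
\[
t^2\sqrt{\log(1/t)\log\log\log(1/t)},
\]
and showed that Hausdorff measures cannot give a characterization. Conditions of porosity type were studied by Kaufman \cite{K2} and Donaire \cite{Don}. All of these results are one-sided, and to our knowledge the following problem has remained open.

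\begin{problem}\label{prob}
Find a geometric condition on $E$ that is necessary and sufficient for removability in $\Lambda_*$. Must a nonremovable set carry a positive Zygmund measure?
\end{problem}

The Cauchy transform of a Zygmund measure lies in $\Lambda_*$, so a set carrying such a measure is not removable. The difficulty is in the converse. If $f\in\Lambda_*$, then $\bar\partial f$ is only a distribution. Moreover, \eqref{eq:zm} expresses a cancellation and does not pass to smaller measures, so Frostman's lemma does not apply.

We solve Problem~\ref{prob} as follows. Choose a square with $E$ in its interior, and give it mass equal to its area. Two moves are allowed. A square may be replaced by its four children, which share its mass equally; this is free. Or it may be replaced by one child, which receives all of its mass; this costs the mass moved. Let $\cS(E)$ be the infimum of the total cost of finite sequences of moves after which all the closed squares miss $E$. If $\gamma$ denotes the analytic capacity of $\Lambda_*$, we prove
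\begin{equation}\label{eq:main}
\gamma(E)\asymp\cS(E)\asymp\sup\{\mu(E):\ \mu\ge0\text{ on }E\text{ satisfies \eqref{eq:zm} with }C=1\}.
\end{equation}
In particular, $E$ is removable if and only if $\cS(E)=0$ (Theorem~\ref{thm:removable}). For a given initial square, the least cost depends only on which of its closed dyadic subsquares meet $E$, and it is computed by the recursion \eqref{eq:rec}.

The third question has a negative answer. For every $\delta>0$ there are a nonremovable compact set and a $(1+\delta)$-bi-Lipschitz map of the plane that sends it to a removable set (Theorem~\ref{thm:bilip}). The capacity $\gamma$ is also not semiadditive (Corollary~\ref{cor:semi}). Hence no bi-Lipschitz invariant condition can replace ours, and no subadditive content can replace $\cS$ in \eqref{eq:main}.

Our formulation in terms of two capacities follows the work of Cao, Jiang and Li \cite{CJL} on $Q_K$ spaces, which builds on that of Hu and Zhou (see \cite{HZ}). They move an extremal problem for analytic functions to dyadic step functions, and use finite-dimensional duality to compare the resulting capacity with a second capacity defined by a minimal cost. Their counterexample is built on a tree in which each node has either one child or a full set of children. In our setting the finite problem is a linear program, and trees with this branching rule solve its dual up to a dimensional factor. The solution of the primal problem can be taken nonnegative, which is the source of the positive measure in \eqref{eq:main}.

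To return from one dyadic grid to all cubes, we average over translations. This device is due to Garnett and Jones \cite{GJ} for BMO, and Nicolau and Soler i Gibert \cite{NS} used it for approximation in the Zygmund class. The martingale view of Zygmund measures is Makarov's \cite{M}, and our counterexample starts from Kahane's set. We include proofs of everything we need from these papers.

Section~\ref{sec:prelim} fixes notation and proves the estimates that connect step functions with analytic functions. Section~\ref{sec:cap} compares the two capacities and describes the sets that carry Zygmund measures in $\R^n$. Removability is treated in Section~\ref{sec:rem}, and the bi-Lipschitz counterexample is constructed in Section~\ref{sec:bilip}.

Implied constants in $\lesssim$ and $\asymp$ depend only on the dimension and on the exponent $\beta$ of Definition~\ref{def:weight}.

\section{Preliminaries}\label{sec:prelim}

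\subsection{Definitions and notation}

A \emph{cube} is a set $Q=x+[0,s)^n$, with side $\ell(Q)=s$ and volume $|Q|=s^n$. The phrase ``almost every cube of side $s$'' refers to the corner $x$. Two cubes are \emph{adjacent} if one is obtained from the other by a translation of one side length along a coordinate axis.

Bisection of $Q$ gives $2^n$ children. We write $\cD_k(Q)$ for the descendants of generation $k$, and $\cD(Q)=\bigcup_{k\ge0}\cD_k(Q)$. The symbol $P'$ denotes a child of $P$, and $\av_{P'}$ is the mean over the children. The mean of a function $h$ on $P$ is $h_P$. When a compact set $E$ is given, a cube is called \emph{free} if its closure is disjoint from $E$.

\begin{definition}\label{def:weight}
A \emph{weight} is a nondecreasing function $\omega\colon(0,\infty)\to(0,\infty)$ such that $\omega(t)/t^\beta$ is nonincreasing for some $\beta\in[0,1)$.
\end{definition}

Comparison with two geometric series gives
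\begin{equation}\label{eq:sum}
\sum_{k\in\Z}\omega(2^ks)\min\Bigl\{\frac{2^ks}{t},\frac{t}{2^ks}\Bigr\}\lesssim\omega(t),\qquad s,t>0.
\end{equation}
The classical case is $\omega\equiv1$, and in that case we omit the subscript $\omega$.

\begin{definition}
For an open set $U\subseteq\C$, the space $\Lambda_\omega(U)$ consists of the continuous functions on $U$ with
\[
\|f\|_\omega=\sup_{\substack{h\ne0\\ [z-h,z+h]\subset U}}\frac{|f(z+h)+f(z-h)-2f(z)|}{|h|\,\omega(|h|)}<\infty.
\]
A compact set $E$ is \emph{removable for $\Lambda_\omega$} if, for every open $U\supset E$, each $f\in\Lambda_\omega(U)$ that is analytic in $U\setminus E$ is analytic in $U$. The capacity of $E$ is
\[
\gamma_\omega(E)=\sup|f'(\infty)|,\qquad f'(\infty)=\lim_{z\to\infty}zf(z).
\]
Here $f\in\Lambda_\omega(\C)$ is analytic off $E$, vanishes at infinity, and has $\|f\|_\omega\le1$.
\end{definition}

\begin{definition}
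A finite complex Borel measure $\mu$ on $\R^n$ is an \emph{$\omega$-Zygmund measure} if
\[
[\mu]_\omega=\sup_{Q,\widetilde Q\text{ adjacent}}\frac{|\mu(Q)-\mu(\widetilde Q)|}{|Q|\,\omega(\ell(Q))}<\infty.
\]
Let $Z_\omega(E)$ be the supremum of $|\mu(E)|$ over the measures supported on $E$ with $[\mu]_\omega\le1$. Let $Z_\omega^+(E)$ be the same supremum over positive measures.
\end{definition}

A function $T\colon\cD(Q)\to\C$ is \emph{additive} if $T(P)=\sum_{P'}T(P')$. We say that it has \emph{increments at most $A$} if
\begin{equation}\label{eq:incr}
\Bigl|\frac{T(P')}{|P'|}-\frac{T(P)}{|P|}\Bigr|\le A\,\omega(\ell(P))
\end{equation}
for every $P$ and every child $P'$.

\begin{lemma}\label{lem:additive}
\begin{enumerate}[label=\rm(\roman*)]
\item An $\omega$-Zygmund measure $\mu$ is additive on every $\cD(Q)$, with increments at most $n[\mu]_\omega$.
\item If $f\in\Lambda_\omega(U)$ and $Q$ is a square with $\overline Q\subset U$, then
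\[
T_f(P)=\frac1{2i}\oint_{\partial P}f(\zeta)\,d\zeta
\]
is additive on $\cD(Q)$, with increments at most $4\|f\|_\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any two children of $P$ are joined by a chain of at most $n$ adjacent pairs of children. The density on $P$ is the mean of the densities on its children. This proves (i).

In (ii), additivity holds because interior edges cancel. Write $\Delta_hf(z)=f(z+h)-f(z)$. For the square $P$ with lower left corner $z$ and side $s$,
\[
2i\,T_f(P)=\int_0^s\bigl(i\Delta_sf(z+iu)-\Delta_{is}f(z+u)\bigr)\,du.
\]
Let $h,k\in\{s,is\}$ and $c=w+(h+k)/2$. Then $\Delta_h\Delta_kf(w)$ is the difference of the two symmetric second differences of $f$ at $c$ with steps $(h+k)/2$ and $(h-k)/2$. Thus $|\Delta_h\Delta_kf(w)|\le2\|f\|_\omega s\,\omega(s)$ when the points involved lie in $\overline Q$. For adjacent $P,\widetilde P\subset Q$ it follows that
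\[
|T_f(P)-T_f(\widetilde P)|\le2\|f\|_\omega|P|\,\omega(s).
\]
The argument for (i) now applies with $n=2$.
\end{proof}

\subsection{Translated grids and averaging}

We call $\psi\in L^1(\R^n)$ a \emph{test function at scale $t$} if $\int\psi=0$ and, for some $x_0$ and all $y$,
\begin{equation}\label{eq:test}
\int\Bigl(1+\frac{|x-x_0|}{t}\Bigr)|\psi(x)|\,dx\le1,\qquad
\|\psi(\cdot+y)-\psi\|_1\le\frac{|y|}{t}.
\end{equation}
Fix $L>0$ and put $s_k=2^{-k}L$. For $\alpha\in[0,L)^n$ and $k\ge0$, let $\EE_k^\alpha$ replace a function by its mean on each cube $\alpha+s_k(j+[0,1)^n)$, $j\in\Z^n$.

\begin{lemma}\label{lem:average}
Let $h^\alpha(x)$ be a bounded Borel function of $(\alpha,x)$. Suppose that $h^\alpha=\EE_N^\alpha h^\alpha$ for some fixed $N$, and that
\[
|\EE_0^\alpha h^\alpha|\le\omega(L),\qquad
|\EE_{k+1}^\alpha h^\alpha-\EE_k^\alpha h^\alpha|\le\omega(s_k)\quad(0\le k<N).
\]
Then $h=L^{-n}\int_{[0,L)^n}h^\alpha\,d\alpha$ satisfies $\bigl|\int h\psi\bigr|\lesssim\omega(t)$ for every test function $\psi$ at scale $t$.
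\end{lemma}

\begin{proof}
The operators $\EE_0^\alpha$ and $\EE_{k+1}^\alpha-\EE_k^\alpha$ are self-adjoint projections. Hence
\begin{equation}\label{eq:expand}
\Bigl|\int h^\alpha\psi\Bigr|\le\omega(L)\|\EE_0^\alpha\psi\|_1
+\sum_{k=0}^{N-1}\omega(s_k)\|\EE_{k+1}^\alpha\psi-\EE_k^\alpha\psi\|_1.
\end{equation}
For every $\alpha$, the second bound in \eqref{eq:test} gives
\[
\|\EE_k^\alpha\psi-\psi\|_1\le s_k^{-n}\int_{[-s_k,s_k]^n}\|\psi(\cdot+y)-\psi\|_1\,dy\lesssim\frac{s_k}{t}.
\]
For large cubes we use the average in $\alpha$. Put $R_x=x+[0,s_k)^n$. Since $L$ is a multiple of $s_k$ and $\int\psi=0$,
\begin{align*}
L^{-n}\int_{[0,L)^n}\|\EE_k^\alpha\psi\|_1\,d\alpha
&=s_k^{-n}\int_{\R^n}\Bigl|\int_{R_x}\psi\Bigr|\,dx\\
&\le s_k^{-n}\int|\psi(y)|\int|\one_{R_x}(y)-\one_{R_x}(x_0)|\,dx\,dy\\
&\lesssim\int|\psi(y)|\frac{|y-x_0|}{s_k}\,dy\le\frac t{s_k}.
\end{align*}
After averaging, the $k$th term of the sum in \eqref{eq:expand} is therefore at most a constant times $\omega(s_k)\min\{s_k/t,t/s_k\}$. The first term is at most a constant times $\omega(L)\min\{1,t/L\}\le\omega(t)$. Now apply \eqref{eq:sum}.
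\end{proof}

\subsection{The Cauchy transform}

The next lemma is a standard Littlewood--Paley argument.

\begin{lemma}\label{lem:cauchy}
Let $\mu$ be a finite positive measure on a compact set $E\subset\C$. Suppose that $|\int\psi\,d\mu|\le\omega(t)$ for all $t>0$ and all continuous test functions $\psi$ at scale $t$. Then there is a continuous function $f$ on $\C$, analytic off $E$ and vanishing at infinity, such that
\[
\|f\|_\omega\lesssim1,\qquad \pi f'(\infty)=\mu(E).
\]
\end{lemma}

\begin{proof}
Fix a Schwartz function $\chi$ whose Fourier transform equals $1$ near the origin, and put $\varphi(z)=4\chi(2z)-\chi(z)$. Since $\widehat\varphi$ vanishes near the origin, there is a Schwartz function $\Psi$ of mean zero with $\bar\partial\Psi=\varphi$. For $j\in\Z$ set
\[
f_j(z)=\int2^j\Psi(2^j(z-w))\,d\mu(w).
\]
If $\Theta$ is $\Psi$ or one of its second derivatives, then $w\mapsto4^j\Theta(2^j(z-w))$ is a fixed multiple of a test function at scale $2^{-j}$. Consequently
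\[
\|f_j\|_\infty\lesssim\min\{2^{-j}\omega(2^{-j}),\,2^j\mu(E)\},\qquad
\|\nabla^2f_j\|_\infty\lesssim2^j\omega(2^{-j}).
\]
So $f=\sum_jf_j$ converges uniformly and vanishes at infinity. By \eqref{eq:sum},
\[
|f(z+h)+f(z-h)-2f(z)|\lesssim\sum_j\omega(2^{-j})\min\{2^{-j},2^j|h|^2\}\lesssim|h|\,\omega(|h|).
\]
The series $\sum_j\bar\partial f_j$ telescopes to $\mu$ in the sense of distributions. By Weyl's lemma and Liouville's theorem, $f$ coincides with $\frac1\pi\int(z-w)^{-1}d\mu(w)$ off $E$. This gives the remaining assertions.
\end{proof}

\section{Capacities and smooth measures}\label{sec:cap}

In this section $E$ is a compact subset of $\R^n$. For a cube $Q$, let $\cA_N(Q)$ be the set of functions $h\ge0$ on $Q$ with three properties: $h$ is constant on each cube of $\cD_N(Q)$; it vanishes on the free cubes of $\cD_N(Q)$; and
\[
|h_{P'}-h_P|\le\omega(\ell(P)),\qquad P\in\cD(Q).
\]

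\begin{definition}
The first dyadic capacity is
\[
C_\omega(E;Q)=\inf_{N\ge0}\ \sup_{h\in\cA_N(Q)}\int_Qh.
\]
\end{definition}

A \emph{tree} with root $Q$ is a finite family $\cT\subset\cD(Q)$ that contains $Q$ and the parent of each of its other members, and in which every member has no child, exactly one child, or all $2^n$ children. Members with no child in $\cT$ are \emph{leaves}. The root has mass $m(Q)=|Q|$, and each member divides its mass equally among its children in $\cT$. The \emph{cost} of the tree is
\[
c_\omega(\cT)=\sum_{P\in\cT\text{ with one child}}m(P)\,\omega(\ell(P)).
\]
The tree \emph{avoids} $E$ if all its leaves are free.

\begin{definition}
The second dyadic capacity is
\[
D_\omega(E;Q)=\inf\{c_\omega(\cT):\cT\text{ has root }Q\text{ and avoids }E\},
\]
where $\inf\varnothing=\infty$. The \emph{tree content} of $E$ is
\[
\cS_\omega(E)=\inf\{D_\omega(E;Q):E\subset\operatorname{int}Q\}.
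\]
\end{definition}

The content $\cS_\omega$ is monotone and translation invariant. Put $\Phi(P)=D_\omega(E;P)/|P|$. When $Q$ and $N$ are fixed, define $\Phi_N(P)$ for $P\in\cD_k(Q)$, $k\le N$, in the same way, using only trees with no member below generation $N$ of $Q$. Then $\Phi_N(P)$ decreases to $\Phi(P)$.

\begin{lemma}\label{lem:rec}
On $\cD_N(Q)$, the function $\Phi_N$ equals $0$ on free cubes and $\infty$ on the others. On earlier generations,
\begin{equation}\label{eq:rec}
\Phi_N(P)=\min\Bigl\{\av_{P'}\Phi_N(P'),\ \ \omega(\ell(P))+\min_{P'}\Phi_N(P')\Bigr\}.
\end{equation}
The function $\Phi$ satisfies the same recursion, and it has the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item If $P_1,\dots,P_r\in\cD(P)$ partition $P$, then $|P|\Phi(P)\le\sum_i|P_i|\Phi(P_i)$.
\item If $R\in\cD_j(P)$, then $\Phi(P)\le j\,\omega(\ell(P))+\Phi(R)$.
\item If $\Phi(P)=0$, then $\Phi=0$ on $\cD(P)$.
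\item If the interior of $P$ is disjoint from $E$, then $\Phi(P)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $P$ is free, both sides of \eqref{eq:rec} vanish. Otherwise the root of a tree avoiding $E$ has all its children or one child. The cost of the subtree below a child is proportional to the mass of that child. This gives \eqref{eq:rec}, and we let $N\to\infty$ to obtain the recursion for $\Phi$.

Statements (i) and (ii) follow by iteration. If $\Phi(P)=0$, the minimum must be attained by its first term, which proves (iii).

For (iv), partition $P$ into the cubes of $\cD_k(P)$. Those whose closures do not touch $\partial P$ are free. The others fill a proportion at most $2n2^{-k}$ of $P$, and each has a free grandchild. By (i) and (ii), $\Phi(P)\le4n2^{-k}\omega(\ell(P))$ for every $k$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $A>0$. Let $T$ be additive on $\cD(Q)$, vanish on free cubes, and have increments at most $A$. Then $|T(Q)|\le A\,D_\omega(E;Q)$. More precisely, $|T(Q)|\le A|Q|\Phi_N(Q)$ whenever $T$ vanishes on the free cubes of $\cD_N(Q)$.
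\end{lemma}

\begin{proof}
Put $u(P)=|T(P)|/(A|P|)$. Then $u\le\Phi_N$ on $\cD_N(Q)$. Additivity gives $u(P)\le\av_{P'}u(P')$, and \eqref{eq:incr} gives $u(P)\le\omega(\ell(P))+u(P')$ for each child. Backward induction with \eqref{eq:rec} yields $u(Q)\le\Phi_N(Q)$. Now let $N\to\infty$.
\end{proof}

The converse is the main step. It produces a nonnegative function, although Lemma~\ref{lem:upper} allows complex values.

\begin{lemma}\label{lem:lower}
Let $a$ be a finite number with $0\le a\le\Phi_N(Q)$. There is a function $h$ with $h_Q=a$ and $2^{-n}h\in\cA_N(Q)$. Its values on the cubes of $\cD_N(Q)$ depend only on $a$, on $\ell(Q)$, and on which of these cubes are free.
\end{lemma}

\begin{proof}
We define the means $h_P$ from the top down, keeping $0\le h_P\le\Phi_N(P)$. Start with $h_Q=a$. Suppose that $h_P$ has been chosen, with $P$ of generation less than $N$. The function
\[
G(s)=\av_{P'}\min\{s,\Phi_N(P')\},\qquad s\ge0,
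\]
is continuous and satisfies $0\le G(s)\le s$. It is unbounded if some $\Phi_N(P')$ is infinite. Otherwise it attains the value $\av_{P'}\Phi_N(P')$, which is at least $h_P$ by \eqref{eq:rec}. In both cases there is a least $s$ with $G(s)=h_P$, and $s\ge h_P$. Set
\[
h_{P'}=\min\{s,\Phi_N(P')\}.
\]
These numbers lie in $[0,\Phi_N(P')]$ and have mean $h_P$.

By \eqref{eq:rec}, $\Phi_N(P')\ge h_P-\omega(\ell(P))$. Hence $h_{P'}\ge h_P-\omega(\ell(P))$ for every child. Since the mean is $h_P$, this forces
\[
h_{P'}\le h_P+(2^n-1)\,\omega(\ell(P)).
\]
Let $h$ equal $h_P$ on each $P\in\cD_N(Q)$. It vanishes on the free cubes because $\Phi_N$ does.
\end{proof}

\begin{theorem}\label{thm:duality}
For every compact set $E$ and every cube $Q$,
\[
C_\omega(E;Q)\le D_\omega(E;Q)\le2^nC_\omega(E;Q).
\]
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:upper} to $T(P)=\int_Ph$ with $h\in\cA_N(Q)$, and then apply Lemma~\ref{lem:lower}. We obtain
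\[
\sup_{h\in\cA_N(Q)}\int_Qh\le|Q|\Phi_N(Q)\le2^n\sup_{h\in\cA_N(Q)}\int_Qh.
\]
Take the infimum over $N$.
\end{proof}

These capacities refer to one grid. To remove that dependence, translate $E$ and choose $L$ so that $E\subset(0,L)^n$. For $\alpha\in[0,L)^n$, the cube $Q_\alpha=\alpha+[-L,L)^n$ contains $E$ in its interior. Set
\[
\overline D_\omega(E)=L^{-n}\int_{[0,L)^n}D_\omega(E;Q_\alpha)\,d\alpha\ \ge\ \cS_\omega(E).
\]
Measurability of the integrand is checked in the next proof.

\begin{proposition}\label{prop:frostman}
There is a positive measure $\mu$ on $E$ with $\mu(E)\ge\overline D_\omega(E)$ and $[\mu]_\omega\lesssim1$. It satisfies
\begin{equation}\label{eq:mutest}
\Bigl|\int\psi\,d\mu\Bigr|\lesssim\omega(t)
\end{equation}
for every continuous test function $\psi$ at scale $t$.
\end{proposition}

\begin{proof}
Fix $N\ge2$. The cube $Q_\alpha$ has a free grandchild: take a leftmost one in the first coordinate if $\alpha_1\le L/2$, and a rightmost one otherwise. Therefore
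\[
\Phi_N(Q_\alpha)\le\omega(2L)+\omega(L)\le3\omega(L).
\]
Let $h^\alpha$ be the function of Lemma~\ref{lem:lower} for $Q_\alpha$ and $a=\Phi_N(Q_\alpha)$, extended by zero.

For each position in $\cD_N(Q_\alpha)$, the set of $\alpha$ for which the corresponding cube is free is relatively open. Thus $[0,L)^n$ splits into finitely many Borel sets, on each of which $h^\alpha$ is a translate of one step function. So $h^\alpha(x)$ is a bounded Borel function. It also follows that $D_\omega(E;Q_\alpha)=\lim_N|Q_\alpha|\Phi_N(Q_\alpha)$ is Borel.

The children of $Q_\alpha$ belong to the grid of $\EE_0^\alpha$, and the means of $h^\alpha$ on them are at most $3\cdot2^n\omega(L)$. Hence Lemma~\ref{lem:average} applies to $h^\alpha/(3\cdot2^n)$. The positive measure
\[
d\mu_N=\Bigl(L^{-n}\int_{[0,L)^n}h^\alpha\,d\alpha\Bigr)dx
\]
therefore satisfies \eqref{eq:mutest} uniformly in $N$. Its mass lies between $\overline D_\omega(E)$ and $3(2L)^n\omega(L)$, and its support is within distance $\sqrt n\,2^{1-N}L$ of $E$. A weak-star limit point $\mu$ is supported on $E$, has mass at least $\overline D_\omega(E)$, and satisfies \eqref{eq:mutest}.

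It remains to bound $[\mu]_\omega$. Let $Q,\widetilde Q$ be adjacent cubes of side $t$, and put $\psi=(\one_Q-\one_{\widetilde Q})/|Q|$. Let $\eta_\varepsilon$ be a smooth probability density supported in $(-\varepsilon,0)^n$. For $\varepsilon\le t$, the functions $\psi*\eta_\varepsilon$ are a fixed multiple of continuous test functions at scale $t$. They converge boundedly to $\psi$ at every point, because cubes are half-open. So \eqref{eq:mutest} holds for $\psi$, and $[\mu]_\omega\lesssim1$.
\end{proof}

\begin{theorem}\label{thm:measures}
For every weight $\omega$ and every compact set $E\subset\R^n$,
\[
Z_\omega^+(E)\asymp Z_\omega(E)\asymp\cS_\omega(E)\asymp\overline D_\omega(E).
\]
Moreover, the following are equivalent.
\begin{enumerate}[label=\rm(\roman*)]
\item $E$ carries no nonzero positive $\omega$-Zygmund measure.
\item $\cS_\omega(E)=0$.
\item For every $s>0$, $D_\omega(E;P)=0$ for almost every cube $P$ of side $s$.
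\item $E$ carries no nonzero complex $\omega$-Zygmund measure.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mu$ be supported on $E$ with $[\mu]_\omega\le1$, and let $E\subset\operatorname{int}Q$. Lemmas~\ref{lem:additive} and~\ref{lem:upper} give $|\mu(E)|=|\mu(Q)|\le nD_\omega(E;Q)$. Together with Proposition~\ref{prop:frostman}, this yields
\[
Z_\omega^+(E)\le Z_\omega(E)\le n\cS_\omega(E)\le n\overline D_\omega(E)\lesssim Z_\omega^+(E).
\]
In particular, (i) implies (ii).

Assume (ii), and choose $L=2^ks$ with $k$ large. Then $\overline D_\omega(E)=0$, so $\Phi(Q_\alpha)=0$ for almost every $\alpha$. For such $\alpha$, Lemma~\ref{lem:rec}(iii) gives $\Phi=0$ on all cubes $\alpha+s(j+[0,1)^n)$ inside $Q_\alpha$. Those outside $Q_\alpha$ are free. This proves (iii).

Assume (iii), and let $\mu$ be an $\omega$-Zygmund measure on $E$. By Lemma~\ref{lem:upper}, $s^{-n}\mu(x+[0,s)^n)=0$ for almost every $x$. These functions converge to $\mu$ as distributions when $s\to0$, so $\mu=0$. Thus (iv) holds, and (iv) clearly implies (i).
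\end{proof}

\section{\texorpdfstring{Removable sets for $\Lambda_\omega$}{Removable sets}}\label{sec:rem}

We now take $n=2$. The case $\omega\equiv1$ of the next theorem solves Problem~\ref{prob}.

\begin{theorem}\label{thm:removable}
For every weight $\omega$ and every compact set $E\subset\C$,
\[
\gamma_\omega(E)\asymp\cS_\omega(E)\asymp Z_\omega^+(E).
\]
Moreover, the following are equivalent.
\begin{enumerate}[label=\rm(\roman*)]
\item $E$ is removable for $\Lambda_\omega$.
\item $\gamma_\omega(E)=0$.
\item $\cS_\omega(E)=0$.
\item $E$ carries no nonzero positive $\omega$-Zygmund measure.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f$ be admissible for $\gamma_\omega(E)$, and let $E\subset\operatorname{int}Q$. By Cauchy's theorem, $T_f$ vanishes on free squares and $T_f(Q)=\pi f'(\infty)$. Lemmas~\ref{lem:additive} and~\ref{lem:upper} give
\[
\pi|f'(\infty)|\le4D_\omega(E;Q).
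\]
Hence $\gamma_\omega(E)\lesssim\cS_\omega(E)$. The reverse bound follows by applying Lemma~\ref{lem:cauchy} to a constant multiple of the measure in Proposition~\ref{prop:frostman}. With Theorem~\ref{thm:measures}, this proves the comparisons and the equivalence of (ii), (iii) and (iv). Liouville's theorem shows that (i) implies (ii).

Finally, assume (iii). Let $f\in\Lambda_\omega(U)$ be analytic in $U\setminus E$, and fix $s>0$. By Theorem~\ref{thm:measures}(iii) and Lemmas~\ref{lem:additive} and~\ref{lem:upper}, we have $T_f(P)=0$ for almost every square $P$ of side $s$ with $\overline P\subset U$. By continuity this holds for all such squares. The function
\[
f_s(z)=s^{-2}\int_{z+[0,s)^2}f
\]
is of class $C^1$ on the open set where $z+[0,s]^2\subset U$. There it satisfies
\[
\bar\partial f_s(z)=s^{-2}T_f(z+[0,s)^2)=0.
\]
Since $f_s\to f$ locally uniformly in $U$ as $s\to0$, the function $f$ is analytic in $U$.
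\end{proof}

The little Zygmund class $\lambda_*(U)$ consists of the functions in $\Lambda_*(U)$ whose second differences are $o(|h|)$, uniformly in $z$.

\begin{corollary}
A compact set $E\subset\C$ is removable for $\lambda_*$ if and only if $\cS_\omega(E)=0$ for every weight $\omega$ with $\omega(0+)=0$.
\end{corollary}

\begin{proof}
Suppose that $\cS_\omega(E)>0$ for such a weight. Theorem~\ref{thm:removable} gives a nonconstant bounded function in $\Lambda_\omega(\C)$ that is analytic off $E$. It belongs to $\lambda_*(\C)$ and is not entire.

Conversely, let $f\in\lambda_*(U)$ be analytic in $U\setminus E$. Let $\eta(s)$ be the supremum of $|f(z+h)+f(z-h)-2f(z)|/|h|$ over segments in $U$ with $0<|h|\le s$. Then $\eta$ is bounded and $\eta(0+)=0$. The function
\[
\omega(t)=\min\{1,t^{1/2}\}+\sup_{s>0}\eta(s)\min\{1,(t/s)^{1/2}\}
\]
is a weight with $\beta=1/2$ and $\omega(0+)=0$. Since $\omega\ge\eta$, we have $f\in\Lambda_\omega(U)$, and Theorem~\ref{thm:removable} applies.
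\end{proof}

For the rest of the paper $\omega\equiv1$. The recursion gives a series test for removability, in which the relative size of the holes may tend to zero. Dyadic squares here are those of the standard grid.

\begin{theorem}\label{thm:porous}
Let $0=N_0<N_1<\cdots$ be integers, and put $m_k=N_k-N_{k-1}$. Suppose that, for every $k\ge1$, each dyadic square of side $2^{-N_{k-1}}$ contains a dyadic square of side $2^{-N_k}$ whose interior misses the compact set $E$. If
\[
\sum_{k\ge1}4^{-m_k}=\infty,
\]
then $E$ is removable for $\Lambda_*$.
\end{theorem}

\begin{proof}
Let $H_k$ be the supremum of $\Phi$ over the dyadic squares of side $2^{-N_k}$. Lemma~\ref{lem:rec} gives $H_{k-1}\le m_k$ and $H_{k-1}\le H_k$. Suppose that $H_0>0$. We claim that
\begin{equation}\label{eq:lyap}
\frac1{H_{k-1}}\ge\frac1{H_k}+\frac{4^{-m_k}}4.
\end{equation}
If $H_k>2m_k$, then $1/H_{k-1}\ge1/m_k\ge1/H_k+1/(2m_k)$, which is enough.

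Otherwise put $j=\lfloor H_k/2\rfloor\le m_k$. Let $P$ be a dyadic square of side $2^{-N_{k-1}}$, and let $R\subseteq P$ be the $j$th ancestor of the square given by the hypothesis. Then $\Phi(R)\le j$ and $|R|/|P|=4^{j-m_k}$. Partition $P\setminus R$ into squares of side $2^{-N_k}$. Since $4^j\ge j+1>H_k/2$, Lemma~\ref{lem:rec}(i) gives
\[
\Phi(P)\le H_k-4^{j-m_k}(H_k-j)\le H_k\Bigl(1-\frac{4^{-m_k}H_k}{4}\Bigr).
\]
This proves \eqref{eq:lyap}.

Summing \eqref{eq:lyap} gives $1/H_0=\infty$, a contradiction. So $\Phi$ vanishes on all dyadic unit squares. Take a square with integer vertices and side a power of two that contains $E$ in its interior. Lemma~\ref{lem:rec}(i), applied to this square, shows that $\cS(E)=0$.
\end{proof}

\begin{remark}
The series condition is sharp. Start from the closed unit square. At step $k$, divide each remaining square into $4^{m_k}$ congruent closed squares and discard one of them. The resulting set $E$ has area $\prod_k(1-4^{-m_k})$. If the series converges, then $\one_E\,dx$ is a nonzero Zygmund measure. Such a set is therefore removable exactly when its area is zero, wherever the discarded squares are placed.
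\end{remark}

\section{Bi-Lipschitz maps}\label{sec:bilip}

The positive measure in Theorem~\ref{thm:removable} allows us to prove removability by a counting argument. We use this to answer the third question.

\begin{theorem}\label{thm:bilip}
There is a compact set $E\subset\C$ of zero area that is not removable for $\Lambda_*$ and has the following property. For every $\delta\in(0,1]$ there is a homeomorphism $G$ of $\C$ such that
\[
|z-w|\le|G(z)-G(w)|\le(1+\delta)|z-w|,\qquad z,w\in\C,
\]
and $G(E)$ is removable for $\Lambda_*$.
\end{theorem}

\subsection{Kahane's tree}

We recall the construction of \cite{Kah}. Assign an integer $S(I)\ge0$ to each $4$-adic interval $I\subseteq[0,1)$, starting with $S([0,1))=1$. If $S(I)>0$, its four quarters receive, from left to right, the values
\[
S(I)-1,\qquad S(I)+1,\qquad S(I)+1,\qquad S(I)-1.
\]
If $S(I)=0$, all four receive $0$. Let $S_k$ be the resulting step function of generation $k$, extended by zero to $\R$.

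Under Lebesgue measure on $[0,1)$, the sequence $(S_k)$ is a simple random walk absorbed at $0$. Hence the \emph{gaps}, by which we mean the maximal intervals with $S=0$, cover almost all of $[0,1)$. The compact set
\[
X=\bigcap_{k\ge0}\overline{\{S_k>0\}}
\]
has length zero and misses the interior of every gap.

\begin{lemma}\label{lem:kahane}
The set $X$ carries a Zygmund probability measure $\kappa$.
\end{lemma}

\begin{proof}
The values of $S_k$ on adjacent intervals of generation $k$ differ by at most $2$. This is clear for siblings. For intervals with different parents it follows by induction, because both values are obtained from those of the parents by the map $a\mapsto\max\{a-1,0\}$.

Put $g_k(x)=\int_{-\infty}^xS_k$. Then $|g_{k+1}-g_k|\le4^{-k}$, so $g_k$ converges uniformly to a continuous nondecreasing function $g$, with $|g-g_k|\le2\cdot4^{-k}$. This function increases from $0$ to $1$ and is locally constant off $X$. If $4^{-k}\le h<4^{1-k}$ with $k\ge1$, then $S_k$ varies by at most $18$ on $[x-h,x+h]$. Hence
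\[
|g(x+h)+g(x-h)-2g(x)|\le18h+8h.
\]
For $h\ge1$ this bound is trivial. Take $\kappa=dg$.
\end{proof}

Let $\cL_j$ be the family of maximal $4$-adic intervals with $S=2^j$. Thus $\cL_0=\{[0,1)\}$, and each member of $\cL_{j+1}$ lies in a member of $\cL_j$. By the gambler's ruin formula, the members of $\cL_j$ have total length $2^{-j}$. If $I\in\cL_j$ and $I^-$ is its leftmost quarter, the members of $\cL_{j+1}$ fill the proportion
\begin{equation}\label{eq:p}
p_j=\frac{2^j-1}{2^{j+1}}<\frac12
\end{equation}
of $I^-$.

\subsection{The change of variable}

The \emph{owner} of a gap is the smallest member of $\bigcup_j\cL_j$ that contains it. Put $\rho=1+\delta$ on each gap that lies in the left half of its owner, and $\rho=1$ on the rest of $\R$. Define
\[
F(x)=\int_0^x\rho(u)\,du.
\]
Then $F$ is a homeomorphism of $\R$ with $|x-y|\le|F(x)-F(y)|\le(1+\delta)|x-y|$.

Reflection about the midpoint of $I\in\cL_j$ preserves the values of $S$ on its subintervals. So the gaps owned by $I$ have equal total length in its two halves. Almost every point of $I$ lies in a gap owned by $I$ or by a smaller interval. It follows that
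\begin{equation}\label{eq:FI}
|F(I)|=(1+\delta/2)|I|,\qquad I\in\cL_j.
\end{equation}
Up to a null set, $I^-$ consists of members of $\cL_{j+1}$ and of gaps owned by $I$, and $\rho=1+\delta$ on these gaps. By \eqref{eq:p} and \eqref{eq:FI},
\begin{equation}\label{eq:theta}
\frac1{|F(I^-)|}\sum_{\substack{J\in\cL_{j+1}\\J\subseteq I^-}}|F(J)|
=\frac{(1+\delta/2)p_j}{(1+\delta/2)p_j+(1+\delta)(1-p_j)}
\le\theta:=\frac{2+\delta}{4+3\delta}<\frac12.
\end{equation}
Thus $F$ keeps the total length of each level comparable to $2^{-j}$, but in one quarter of each interval it lowers the share of the next level to at most $\theta<1/2$.

\subsection{Upper bounds on every level}

\begin{proposition}\label{prop:null}
The set $F(X)$ carries no nonzero positive Zygmund measure.
\end{proposition}

\begin{proof}
Let $\nu$ be a positive measure on $F(X)$ with $[\nu]\le1$. The function $g(x)=\nu((-\infty,x))$ satisfies $|g(x+h)+g(x-h)-2g(x)|\le h$. Letting $h\to0$ shows that $\nu$ has no atoms, so $g$ is continuous.

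We first compare densities on nested intervals $J_1\subseteq J$. Let $u$ be $g$ minus its chord on $\overline J$, and let $|u|$ attain its maximum $M$ on $\overline J$ at $x$. Take $h$ to be the distance from $x$ to the nearer endpoint. One of $u(x\pm h)$ vanishes, so $2M\le M+h$ and $M\le|J|/2$. Therefore
\begin{equation}\label{eq:nested}
\Bigl|\frac{\nu(J_1)}{|J_1|}-\frac{\nu(J)}{|J|}\Bigr|\le\frac{2M}{|J_1|}\le\frac{|J|}{|J_1|}.
\end{equation}

For a $4$-adic interval $I$, put $d(I)=\nu(F(I))/|F(I)|$. The image of a quarter of $I$ has length at least $|F(I)|/8$. By \eqref{eq:nested}, $d$ changes by at most $8$ when we pass to a quarter. Also $d(I)=0$ if $S(I)=0$. Passing $S(I)$ times to the leftmost quarter leads to such an interval, and so
\begin{equation}\label{eq:apriori}
d(I)\le8S(I).
\end{equation}

Next, $\nu$ is concentrated on $\bigcup_{J\in\cL_j}F(J)$ for each $j$. Indeed, consider the intervals of generation $k$ that lie neither in a gap nor in a member of $\cL_j$. Their total length tends to zero as $k\to\infty$, and \eqref{eq:apriori} gives $d\le8\cdot2^j$ on them. The $\nu$-measure of their images therefore tends to zero.

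Set $M_j=\sup_{I\in\cL_j}d(I)$. For $I\in\cL_j$, the preceding paragraph and \eqref{eq:theta} give $d(I^-)\le\theta M_{j+1}$. Hence
\[
M_j\le8+\theta M_{j+1},\qquad M_j\le8\cdot2^j.
\]
Iterating the first inequality $i$ times yields $M_j\le16+8\cdot2^j(2\theta)^i$. Since $2\theta<1$, we obtain $M_j\le16$ for every $j$. By \eqref{eq:FI},
\[
\nu(\R)\le16\sum_{J\in\cL_j}|F(J)|\le24\cdot2^{-j}.
\]
Letting $j\to\infty$ gives $\nu=0$.
\end{proof}

\subsection{The planar counterexample and the failure of semiadditivity}

\begin{proof}[Proof of Theorem~\ref{thm:bilip}]
Put $E=X\times[0,1]$ and $G(x+iy)=F(x)+iy$. Then $E$ has zero area, and $G$ satisfies the stated bounds.

Let $\phi(y)=\operatorname{dist}(y,\R\setminus[0,1])$, and consider the nonzero positive measure $\kappa\times\phi\,dy$ on $E$. For horizontally adjacent squares of side $s$, its masses differ by at most $[\kappa]s^2$. For vertically adjacent squares they differ by at most $s^2$, because $\kappa(\R)=1$ and $\phi$ is $1$-Lipschitz. So this is a Zygmund measure, and $E$ is not removable by Theorem~\ref{thm:removable}.

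Suppose that $G(E)=F(X)\times[0,1]$ is not removable. By the same theorem it carries a nonzero positive measure $\mu$ with $[\mu]\le1$. Let $\nu(B)=\mu(B\times\R)$, and let $I,\widetilde I$ be adjacent intervals of length $s$. If $s\le1$, we cover $[0,1]$ by at most $2/s$ disjoint intervals of length $s$ and obtain $|\nu(I)-\nu(\widetilde I)|\le2s$. If $s>1$, the difference is at most $\nu(\R)s$. Thus $\nu$ is a nonzero positive Zygmund measure on $F(X)$, contrary to Proposition~\ref{prop:null}.
\end{proof}

\begin{corollary}\label{cor:semi}
There are compact sets $A_N,B_N\subset\C$ such that
\[
\gamma(A_N)+\gamma(B_N)\longrightarrow0,\qquad \inf_N\gamma(A_N\cup B_N)>0.
\]
\end{corollary}

\begin{proof}
Take $E$ from Theorem~\ref{thm:bilip}. Let $E_N$ be the union of the closed dyadic squares of side $2^{-N}$ that meet $E$, so that $|E_N|\to0$. Let $A_N$ be the union of the closed left halves of these squares, and let $B_N$ be the union of their closed right halves. Then $\gamma(A_N\cup B_N)\ge\gamma(E)>0$.

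Each selected square has a child whose interior misses $A_N$. The interior of every other dyadic square of side $2^{-N}$ misses $A_N$. Lemma~\ref{lem:rec} therefore gives $\cS(A_N)\le|E_N|$, and likewise $\cS(B_N)\le|E_N|$. Apply Theorem~\ref{thm:removable}.
\end{proof}

\begin{remark}
Like Hausdorff content, $\cS$ is defined by an infimum over finite families of cubes and is not given by a closed formula. Theorem~\ref{thm:bilip} and Corollary~\ref{cor:semi} show that it must differ from Hausdorff content in both its invariance and its additivity properties. The map $G$ above is not of class $C^1$, and we do not decide whether $C^1$ diffeomorphisms preserve removability for $\Lambda_*$.
\end{remark}

\end{document}
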